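\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\DeclareMathOperator{\Aff}{Aff}
\newcommand{\eps}{\epsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}

\title{Distinct distances in the plane: beyond $N/\log N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that $N$ points in the plane determine $\gtrsim N/(\log N)^{1-c}$ distinct distances, for an absolute constant $c>0$. This improves the Guth--Katz bound by a power of $\log N$. Using polynomial partitioning at many scales, we show that a nearly extremal set has a large subset which can be realized over a number field of small degree and height. We then study this subset modulo primes. The primes are supplied by the recently proved zero-free half-plane for Dedekind zeta functions.
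\end{abstract}

Erd{\H o}s \cite{E} observed that a square grid of $N$ points determines about $N(\log N)^{-1/2}$ distinct distances, and he conjectured that no planar set does substantially better. Following a plan of Elekes and Sharir \cite{ES}, Guth and Katz \cite{GK} proved a lower bound of order $N/\log N$. Guth \cite{G} later found a shorter route to the bound $N^{1-\eps}$. There has been great progress recently in higher dimensions \cite{TYZ, O1} and on pinned distances \cite{O2}, but as far as we know the planar bound has not moved.

Let $d(P)$ be the set of non-zero distances determined by $P$. Let $Q(P)$ be the set of quadruples in $P^4$ with $|p_1-p_2|=|p_3-p_4|\neq 0$. A \emph{motion} is an orientation-preserving isometry of the plane. For an isometry $g$ we write $P_g=P\cap g^{-1}P$.

\begin{theorem}\label{gk} (Propositions 2.2 and 2.5 in \cite{GK}) If $P$ is a set of $N$ points in the plane and $r\ge2$, then $\lesssim N^3r^{-2}$ motions have $|P_g|\ge r$. Hence $|Q(P)|\lesssim N^3\log N$.
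\end{theorem}

The bound $|d(P)|\gtrsim N/\log N$ follows by Cauchy--Schwarz. Theorem \ref{gk} is sharp for the grid, so no better estimate for $|Q(P)|$ is available. Nevertheless, we prove the following.

\begin{theorem}\label{main} There is an absolute constant $c>0$ so that every set of $N\ge 2$ points in the plane determines $\gtrsim N/(\log N)^{1-c}$ distinct distances.
\end{theorem}

Our $c$ is very small, and the conjectured value $c=1/2$ remains open. The proof uses one very recent result as a black box: a zero-free half-plane for all Dedekind zeta functions (Theorem \ref{qrh} below). It enters only through the estimate (\ref{mertens}), which is also a classical consequence of the generalized Riemann hypothesis.

The proof has two halves. Throughout, ``height'' means absolute logarithmic Weil height.

\begin{theorem}\label{model} There is an absolute constant $C$ so that the following holds for all small $c>0$ and all $N\ge N_0(c)$. Suppose that $|P|=N$ and $|Q(P)|\ge \frac12N^3(\log N)^{1-c}$. Then some subset of at least $N(\log N)^{-Cc}$ points of $P$ has an injection into $\RR^2$ which takes equal distances to equal distances, and which has the following property. The coordinates of the image have height at most $\exp((\log N)^{Cc})$, and they generate a number field of degree at most $\exp((\log N)^{Cc})$.
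\end{theorem}

\begin{theorem}\label{alg} There is an absolute constant $c>0$ so that the following holds for large $N$. Let $H=\exp((\log N)^{1/100})$. Let $P$ be a set of $N$ points in the plane whose coordinates have height at most $H$ and generate a number field of degree at most $H$. Then $|d(P)|> N/(\log N)^{1-c}$.
\end{theorem}

These imply Theorem \ref{main}. Indeed, suppose that $|d(P)|\le N/(\log N)^{1-c}$ with $c$ small enough and $N$ large. By Cauchy--Schwarz, Theorem \ref{model} applies, and the set it produces contradicts Theorem \ref{alg}.

Here is the idea of Theorem \ref{model}. Two pairs $(p,gp)$ determine the motion $g$, and two motions determine the point where they agree. We show that when Theorem \ref{gk} is nearly sharp, these two operations generate much of $P$ from very few points in very few rounds. Cell decompositions of nearly extremal point-line configurations were studied by Solymosi \cite{So}, and by Katz and Silier \cite{KS}, who used them to describe such configurations with few parameters.

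Here is the idea of Theorem \ref{alg}. In the grid $\mathbb Z[i]$, a distance quadruple has $p_1-p_2=\alpha\beta$ and $p_3-p_4=\alpha\bar\beta$, up to units. Typically each of $\alpha,\beta$ has as many prime factors as a random difference. So most quadruples come from rare pairs with twice the usual number of prime factors, as in Erd{\H o}s's multiplication table argument \cite{E2}. For a general set, we use the \emph{two} isometries taking $(p_1,p_2)$ to $(p_3,p_4)$, one of each orientation. We show that each of them contributes the usual number of primes dividing $p_1-p_2$, and that the two contributions are disjoint. The main work is to prove that a large part of the set is evenly spread among residue classes.

\section{Background and notation}

We identify $\RR^2$ with $\CC$ and write motions as $g(z)=\theta_gz+b_g$. We associate to the motion $z\mapsto(\beta z+\gamma)/\bar\beta$ the point of $\mathbb{RP}^3$ spanned by $(\beta,\gamma)\in\CC^2=\RR^4$. The motions taking $p$ to $p'$ then form the line $l_{p,p'}$ with equation $\gamma=\bar\beta p'-\beta p$. We work in a generic affine chart.

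Two such lines with the same $p$, or with the same $p'$, are skew. If $g=(\beta,\gamma)$, then $l_{p,gp}$ joins $g$ to $(i\beta,-i\gamma-2i\beta p)$. So lines $l_{p,gp}$ through $g$ are coplanar exactly when the points $p$ are collinear.

\begin{theorem}\label{part} (Theorem 4.1 in \cite{GK}; see Theorem 1.1 in \cite{G}) For a finite set $X\subset\RR^n$ and $D\ge1$, there is a non-zero polynomial $f$ of degree at most $D$ so that $\RR^n\setminus Z(f)$ is a union of $O_n(D^n)$ disjoint open sets, each containing $O_n(|X|D^{-n})$ points of $X$.
\end{theorem}

\begin{theorem}\label{lines} (Theorem 4.5 in \cite{GK}) Given $n$ lines in $\RR^3$ with at most $B$ in any plane, and $\rho\ge3$, the number of points on at least $\rho$ lines is $\lesssim n^{3/2}\rho^{-2}+nB\rho^{-3}+n\rho^{-1}$.
\end{theorem}

Let $B,B'\subset\CC$ be finite. At most $\min(|B|,|B'|)$ of the lines $l_{p,p'}$ with $p\in B$, $p'\in B'$ lie in a plane or pass through a point. Writing $n_g=|B\cap g^{-1}B'|$, we get
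\begin{equation}\label{bip}
\sum_{g:\ n_g\ge\rho}n_g\lesssim (|B||B'|)^{3/2}\rho^{-1}\qquad(\rho\ge3).
\end{equation}
We also need a standard variant in which the hypothesis on planes is local.

\begin{lemma}\label{joint} Consider any set of incidences between points and $n$ lines in $\RR^3$. Suppose that at each point, at most $L$ of its lines are coplanar, where $L\ge2$. If $\rho\ge2L$, then the points with at least $\rho$ incidences carry $\lesssim n^{3/2}\rho^{-1}+n$ incidences in total.
\end{lemma}

\begin{proof} Let $\rho\le t\le2\sqrt n$, and consider the points with at least $t$ incidences. As long as some plane contains more than $t\sqrt n$ remaining lines, remove those lines. This uses at most $\sqrt n/t$ planes. Each plane contains at most $2n/t$ of our points, because such a point has $t/2$ lines transverse to the plane. Theorem \ref{lines} applies to the other points. So there are $\lesssim n^{3/2}t^{-2}$ points in all, and we sum over dyadic $t$. Finally, at most $\sqrt n$ points lie on more than $2\sqrt n$ lines (Proposition 2.2 in \cite{G}), and they carry at most $2n$ incidences.
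\end{proof}

We use the Szemer\'edi--Trotter theorem \cite{SzTr}: $m$ points and $n$ lines have $\lesssim (mn)^{2/3}+m+n$ incidences. It also holds in $\CC^2$ \cite{To, Za}, and hence in $\CC^d$ by projection.

The next theorem extends the quasi-Riemann hypothesis of \cite{O3}. It is contained in Theorem 17.1 of Liu \cite{Li}. It was also proved by Cureton and Thorner; see Section 3.1 of \cite{CGHN}.

\begin{theorem}\label{qrh} There is an absolute constant $\sigma_0<1$ so that no Dedekind zeta function has a zero with real part greater than $\sigma_0$.
\end{theorem}

Let $F$ be a number field with discriminant $\Delta_F$. The explicit formula \cite{LO} now gives $\sum_{\mathrm N\fq\le x}\log \mathrm N\fq=x+O(x^{\sigma_1}\log(2|\Delta_F|))$, with an absolute $\sigma_1<1$. Primes of degree greater than one fit in the error term. Therefore, for fixed $A>1$,
\begin{equation}\label{mertens}
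\sum_{x<\mathrm N\fq\le x^A,\ \deg\fq=1}\frac1{\mathrm N\fq}=\log A+o(1)\qquad\text{as }\ \frac{\log x}{\log\log(3|\Delta_F|)}\to\infty.
\end{equation}
Koiran \cite{Ko} used this kind of estimate, together with height bounds, to solve polynomial systems modulo small primes.

Finally we fix our conventions. The letter $C$ and the constants in $\lesssim$ and $O(\cdot)$ are absolute. In each proof, $c>0$ is a small constant which is chosen last, $N$ is large in terms of $c$, and
$$\delta=(\log N)^{-c}.$$
We write $X\lessapprox Y$ for $X\le\delta^{-C}Y$, with $C$ independent of $c$. So the factors hidden by $\lessapprox$ can be made smaller than any given power of $\log N$.

\section{Proof of Theorem \ref{model}}\label{secmodel}

We first outline the argument. We fix a scale at which Theorem \ref{gk} is nearly sharp, and we cut the incidences at this scale into nested cells. The smallest cells have $\lessapprox1$ lines. We show that a modest fraction of the lines of a cell determines a much larger fraction. This lets us climb from one smallest cell to the whole configuration. Then we move the few starting points to algebraic positions.

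We have $|Q(P)|=\sum_g|P_g|(|P_g|-1)$, and each dyadic range of $|P_g|$ contributes $O(N^3)$. So there are $r$ and $k=N/r$, with $\log r,\log k\gtrsim\delta\log N$, such that the set $G$ of motions with $r\le|P_g|<2r$ obeys
$$\delta Nk^2\lesssim|G|\lesssim Nk^2.$$
A \emph{flag} is an incidence between a motion $g\in G$ and a line $l_{p,gp}$ with $p\in P_g$. We call $p$ its source and $gp$ its target. There are $\gtrsim\delta N^2k$ flags.

\subsection{Partitioning the plane}

\begin{lemma}\label{planar} Let $X\subset\CC$ have at most $n$ points. Let $D_1,D_2,\dots\in[1,\sqrt n]$ be a finite sequence with $D_i\ge2D_{i+1}$. Then there are partitions of $X$, each refining the next, so that the $i$-th one has the following properties.
\begin{itemize}
\item It has $O(D_i^2)$ parts, each of size $O(n/D_i^2)$.
\item For each motion $g$, only $O(D_i^2)$ of the sets $B\cap g^{-1}B'$, with $B,B'$ parts, are non-empty.
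\item There are $O(D_i)$ special lines in the plane so that, if neither $\ell$ nor $g\ell$ is special, then only $O(D_i)$ of these sets meet the line $\ell$.
\end{itemize}
\end{lemma}

\begin{proof} Let $f_i$ be given by Theorem \ref{part} with degree $D_i$, and let $Z_i=Z(f_if_{i+1}\cdots)$. This curve has degree at most $2D_i$. Its complement has $O(D_i^2)$ components. After we mark and remove $O(D_i^2)$ points, including the singular points, the curve becomes a disjoint union of $O(D_i^2)$ smooth arcs. We also mark the points marked at later stages, and $O(D_i^2)$ more, so that each arc contains at most $n/D_i^2$ points of $X$. We partition $X$ by components, arcs and marked points.

An arc of $Z_i$ either lies in $Z_{i+1}$ or misses it, so the partitions are nested. In the same way, decomposing $Z_i\cup g^{-1}Z_i$, with the marks of both curves, gives the second property. The special lines are the lines contained in $Z_i$.
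\end{proof}

\begin{lemma}\label{collinear} Let $|B|,|B'|\le n$ and $1\le D\le\min(\sqrt n,L/C)$, with $C$ large. The number of motions that take $L$ collinear points of $B$ into $B'$ is $\lesssim n^3D^{-1}L^{-2}+n^2L^{-1}$.
\end{lemma}

\begin{proof} Apply Lemma \ref{planar} to $B\cup B'$ with degree $D$. Let $\ell$ be the line through the $L$ points. If neither $\ell$ nor $g\ell$ is special, then half of the points lie in pieces of size $\gtrsim L/D$. By (\ref{bip}), such pieces have total size $\lesssim D^4(n/D^2)^3D/L$, summed over all motions. This gives the first term.

Suppose that $\ell$ is special; the other case is symmetric. For each of the $L$ points $p$, the data $(p,\ell,gp,g\ell)$ determine $g$ up to two choices. There are $\lesssim n+D^2\lesssim n$ choices for $(p,\ell)$. By Szemer\'edi--Trotter there are $\lesssim n^2L^{-2}+n$ choices for $(gp,g\ell)$. So there are $\lesssim n^3L^{-3}+n^2L^{-1}$ such motions.
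\end{proof}

\subsection{Building the cells}

Let $\Lambda=\delta^{-3}$ and $T_0=\Lambda^{C_0}$, where $C_0$ is a large constant. Define
$$K_j=\min(k,T_j),\quad R_j=\min(r,T_j),\quad S_j=\min(K_j,R_j),\quad T_{j+1}=T_jS_j^{1/100}.$$
Let $J$ be the first index with $K_J=k$ and $R_J=r$. Then $J\lesssim\log\log N+\delta^{-1}\lesssim\delta^{-1}$. We drop the subscript $j$ when it is clear. The exponents of $\Lambda$ in this subsection and the next do not depend on $C_0$, so we may treat these powers of $\Lambda$ as tiny powers of $S$.

\begin{prop}\label{cells} There is a non-empty set of flags with partitions into \emph{cells} of levels $0,\dots,J$, each partition refining the next. There is one cell of level $J$. Each cell of level $j$ has the following properties, where we count only the flags in that cell.
\begin{enumerate}
\item It has at most $\Lambda^CK^3R$ motions, and between $\Lambda^{-C}K^2R^2$ and $\Lambda^CK^2R^2$ lines.
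\item Each of its lines has at least $K/\Lambda$ flags, and each of its motions has at least $R/\Lambda$ flags.
\item At each motion, at most $L=RS^{-1/10}$ lines are coplanar.
\end{enumerate}
\end{prop}

\begin{proof} Apply Lemma \ref{planar} to $P$ with degrees $(r/R_j)^{1/2}$, for the levels with $R_j<r$. At the other levels use the trivial partition. At level $j$ there are $O(r/R)$ parts, of size $O(kR)$. A \emph{pencil} is the set of flags with a given motion, with source in a given part $B$, and with target in a given part $B'$. There are $\lesssim|G|r/R\lesssim N^2k/R$ non-empty pencils.

We discard the pencils with fewer than $R/\Lambda$ flags, those with more than $\Lambda R$ flags, and those with more than $L$ coplanar lines. The first kind has $O(N^2k/\Lambda)$ flags in total. For each of the $O(r^2/R^2)$ pairs $(B,B')$, the second kind has $O(k^3R^2/\Lambda)$ flags, by (\ref{bip}). For each pair there are $O(k^3RS^{-3/10})$ pencils of the third kind, by Lemma \ref{collinear} with $D=S^{1/2}$. So we lose $O(N^2k/\Lambda)$ flags at this level.

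For each pair $(B,B')$, there remain $m\lesssim\Lambda^2k^3R$ motions, by (\ref{bip}), and $n\lesssim k^2R^2$ lines. If $K<k$, we partition these motions by a squarefree polynomial $f$ of degree at most $D=k/K$, and we discard the flags whose motion lies in $Z(f)$. Let us count these flags.
\begin{itemize}
\item Lines not in $Z(f)$ give at most $nD$ flags.
\item At a non-singular point, the lines in $Z(f)$ are coplanar. This gives at most $mL$ flags.
\item At singular points, the lines that are not entirely singular give at most $nD$ flags.
\item By B\'ezout's theorem, at most $D^2$ lines are entirely singular. By Lemma \ref{joint} they give $\lesssim mL+D^3$ flags.
\end{itemize}
The total is again $O(k^3R^2/\Lambda)$ for each pair $(B,B')$.

We do this separately at each level and keep the flags that survive at all levels. Two flags are in the same cell of level $j$ if, at every level $i\ge j$, they have the same pair $(B,B')$ and their motions lie in the same open set of the corresponding partition. So a cell has $\lesssim\Lambda^2K^3R$ motions.

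At level $j$, a pencil lies in one cell, so there are $O(N^2k/R_j)$ pairs (cell, motion). A line is cut by polynomials of total degree $O(k/K_j)$, so there are $O(N^2k/K_j)$ pairs (cell, line). As long as some pair at some level violates (2), we delete its flags. Each pair is deleted at most once. Altogether we have lost $O((J+1)N^2k/\Lambda)=O(\delta^2N^2k)$ flags, so some remain.

It remains to count the lines in a cell. If there are $n$ of them, then the cell has at least $nK/\Lambda$ flags. It has $\lesssim\Lambda^3K^3R^2$ flags, and by Lemma \ref{joint} it has $\lesssim\Lambda n^{3/2}/R+n$ flags. This gives both bounds in (1).
\end{proof}

\subsection{Spreading from one cell}

Fix a cell. For a set $Y$ of its lines, let $Y'$ be the set of its motions that have at least two flags on lines of $Y$. For a set $X$ of its motions, let $X'$ be the set of its lines that have at least two flags at motions of $X$.

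\begin{lemma}\label{grow} Let $S^{-1/5}\le\lambda\le1$.
\begin{itemize}
\item If $|Y|\ge\lambda K^2R^2$, then $|Y'|\ge\Lambda^{-C}\lambda^{1/2}K^3R$.
\item If $|X|\ge\lambda K^3R$, then $|X'|\ge\Lambda^{-C}\lambda^{2/3}K^2R^2$.
\end{itemize}
\end{lemma}

\begin{proof} We may assume that $|Y|=n=\lceil\lambda K^2R^2\rceil$. There are at least $nK/\Lambda$ flags on $Y$. Let $\rho=C\Lambda\lambda^{1/2}R\ge2L$, with $C$ large. By Lemma \ref{joint}, the motions with at least $\rho$ of these flags carry at most a quarter of them. The motions with exactly one carry at most $\Lambda^CK^3R$, which is also less than a quarter. So $|Y'|\ge nK/(2\Lambda\rho)$, as required.

The cell has at most $\Lambda^CK^2R^2=o(|X|R/\Lambda)$ lines, and each line outside $X'$ has at most one flag at $X$. So half of the motions in $X$ have at least $R/(2\Lambda)$ flags on $X'$. Lemma \ref{joint} gives $|X|R/\Lambda\lesssim\Lambda|X'|^{3/2}/R+|X'|$. The last term is negligible, and the second claim follows.
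\end{proof}

We call the passage from $Y$ to $Y''$ a \emph{round}, and we call $|Y|/(K^2R^2)$ the density of $Y$. A round takes density at least $\lambda\in[S^{-1/5},1]$ to density at least $\Lambda^{-C_1}\lambda^{1/3}$. Put $\lambda_0=\Lambda^{-2C_1}$. Iterating in the cell of level $J$, which we call the top cell, we get the following.

\begin{cor}\label{top} Let $S=\min(k,r)$. Starting from any $S^{-1/5}N^2$ lines or any $S^{-1/5}Nk^2$ motions of the top cell, we obtain at least $\lambda_0N^2$ lines in $O(\log\log N)$ rounds.
\end{cor}

Now start from all the lines of one cell of level $0$. We call these the seeds; there are $\lessapprox1$ of them. Suppose that we have density at least $S_j^{-1/5}$ in a cell of level $j$. After one round, the density in the parent cell is at least $\Lambda^{-C_1}S_j^{-1/15-4/100}\ge S_{j+1}^{-1/5}$. So we obtain $\lambda_0N^2$ lines from the seeds in $O(\delta^{-1})$ rounds. Let $P'$ be the set of their sources. Then $|P'|\ge\lambda_0N$.

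\subsection{Moving the seeds}

The motion on two lines $l_{p_1,p_1'}$ and $l_{p_2,p_2'}$, and the line $l_{p,p'}$ through two motions $g$ and $h$, are given by
$$\theta=\frac{p_1'-p_2'}{p_1-p_2},\quad b=p_1'-\theta p_1,\qquad\text{and}\qquad p=\frac{b_h-b_g}{\theta_g-\theta_h},\quad p'=\theta_gp+b_g.$$
The denominators are non-zero. Let $y\in\RR^s$, with $s\lessapprox1$, list the coordinates of the sources and targets of the seeds. Each coordinate of each point of $P'$ is then a quotient of integer polynomials in $y$, of degree and bit size at most $\exp(O(\delta^{-1}))$.

Let $\Omega\subset\RR^s$ be the set where the denominators are non-zero, the resulting points are distinct, and all equalities between distances in $P'$ continue to hold. It contains $y$. It is defined by integer polynomials of degree at most $E$ and bit size at most $\tau$, where $E=\tau=\exp(O(\delta^{-1}))$.

By quantifier elimination (Theorem 14.16 in \cite{BPR}), the projection of such a set to a coordinate axis is defined by integer polynomials of degree $E^{O(s)}$ and bit size $\tau E^{O(s)}$. These bounds do not depend on the number of polynomials. If some projection is infinite, then by root separation it contains a rational number of bit size $\tau E^{O(s)}$. We fix that coordinate at this value. This keeps the degree bound $E$ and multiplies $\tau$ by $E^{O(s)}$.

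After at most $s$ such steps, all projections are finite. So $\Omega$ has a point whose coordinates have degree $E^{O(s)}$ and height $E^{O(s^2)}$. Since $E^{O(s^2)}\le\exp(\delta^{-C})$, this proves Theorem \ref{model}.

\section{Choosing the field}

From now on, $P$ and $H$ are as in Theorem \ref{alg}, and we suppose that $|d(P)|\le N/(\delta\log N)$. Then Section \ref{secmodel} applies to $P$. We keep the numbers $k,r$ and $S=\min(k,r)\ge\exp((\log N)^{9/10})$.

Let $F_1\subset\CC$ be generated by $i$ and the coordinates of $P$. It has an integral primitive element of height $H^{O(1)}$, so every subfield $F$ has $\log|\Delta_F|\le H^{O(1)}$. We need to work in a field that is no larger than necessary, so that different primes give different information. An \emph{$F$-line} is a set $a+bF\subset\CC$ with $b\ne0$.

\begin{prop}\label{field} There are a field $F\subset F_1$ with $\bar F=F$, sets $P_1\subset W\subset F$, and a set $G$ of motions with coefficients in $F$, with the following properties.
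\begin{enumerate}
\item $|W|\le2N$, $|P_1|\gtrapprox N$, and $|d(P_1)|\le|d(P)|$. The points of $W$ and the coefficients of the motions have height $O(H)$.
\item $Nk^2\lessapprox|G|\lesssim Nk^2$, and $|W_g|\gtrapprox r$ for each $g\in G$.
\item For each $p\in W$ there is a set $G_p\subset G$ of $\gtrapprox Nk$ motions taking $p$ into $W$, at most $k$ of them to any one point. Each motion lies in $O(r)$ of the sets $G_p$.
\item If $F'\subsetneq F$ is a subfield and $U,U'$ are $F'$-lines, then at most $S^{-1/10}|G|$ motions of $G$ take $U$ onto $U'$.
\end{enumerate}
\end{prop}

\begin{proof} Call a field $F\subset F_1$ \emph{popular} if there are $F$-lines $U,U'$ so that at least $\lambda_0N^2$ lines $l_{p,p'}$ of the top cell have $(p,p')\in U\times U'$. A motion on two such lines takes $U$ onto $U'$. Conversely, if two distinct motions take $U$ onto $U'$ and agree at $p$, then $p\in U$. So by Corollary \ref{top}, $F$ is popular as soon as the top cell has $S^{-1/5}N^2$ such lines or $S^{-1/5}Nk^2$ such motions. The field $F_1$ is popular. Let $F$ be a minimal popular field, with $F$-lines $U,U'$.

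We claim that $F_0=F\cap\bar F$ is popular, so that $\bar F=F$. Let $X\subset P\cap U$ with $|X|\ge\lambda_0N/4$. An orientation-reversing isometry $g$ conjugates the ratios $(p_3-p_1)/(p_2-p_1)$. Hence $X_g$ lies in an $F_0$-line. Let $\mathcal E$ be the set of pairs of distinct points of $X$ whose $F_0$-line contains fewer than $\log N$ points of $X$. Theorem \ref{gk}, applied to $X\cup\bar X$, shows that $\mathcal E\times\mathcal E$ contains $O(N^3\log\log N)$ distance quadruples. By Cauchy--Schwarz, $|\mathcal E|^2\lesssim|d(P)|N^3\log\log N$, and so $|\mathcal E|=o(|X|^2)$.

Now view $U$ as an affine space over $F_0\subset\CC$. By the complex Szemer\'edi--Trotter theorem, the $F_0$-lines with between $\log N$ and $t$ points of $X$ contain $\lesssim|X|^2/\log N+t|X|$ pairs. So some $F_0$-line contains $\gtrsim|X|$ points of $X$. Repeating this, we cover all but $\lambda_0N/4$ points of $P\cap U$ by $\lessapprox1$ such $F_0$-lines. We do the same for $U'$. Then some pair of $F_0$-lines accounts for $\gtrapprox N^2$ lines of the top cell. This proves the claim.

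Next keep exactly $\lceil k/\Lambda\rceil$ flags of the top cell on each of its lines with $(p,p')\in U\times U'$. This gives $\gtrapprox N^2k$ flags. Repeatedly delete the flags of any motion with fewer than $\delta^Cr$ flags, and of any source or target with fewer than $\delta^CNk$ flags. If $C$ is large, half of the flags survive. Let $P_1,P_1',G_1$ be the surviving sources, targets and motions. Fix $g_0\in G_1$, and put
$$W=P_1\cup g_0^{-1}P_1'\subset U,\qquad G=g_0^{-1}G_1\cup G_1^{-1}g_0.$$
Change coordinates by a similarity taking two points of $P_1$ to $0$ and $1$. Then $U$ becomes $F$. We take $G_p$ from the surviving flags at $p$, using just one of the roles of source and target. Properties (1)--(3) follow from the construction. Property (4) holds because $F'$ is not popular.
\end{proof}

\section{Residue classes}

Let $\eps>0$ be a small absolute constant, to be fixed in Section \ref{secmix}, and let $A=\exp(1001)$. Put
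$$x_1=\exp((\log N)^{1/10}),\qquad x_{i+1}=x_i^{8A/\eps}.$$
Let $I$ be the largest index with $x_{I+1}\le\exp((\log N)^{1/5})$. Then $I$ is comparable to $\log\log N$, with absolute constants. Note that $H^{O(1)}=x_1^{o(1)}$.

From now on $\fq$ denotes a prime of $F$ of degree one whose norm $q$ lies in one of the intervals $(x_i,x_i^A]$, $i\le I$. The \emph{weight} of a set of such primes is $\sum 1/q$. A non-zero element of $F$ of height $O(H)$ is a unit at all but $H^{O(1)}$ primes.

\subsection{Large classes are rare}

Let $X\subset F^2$ be finite. A \emph{class} modulo $\fq$ is the set $B$ of all $\fq$-integral points of $X$ with a given residue. We write $\mu(B)=|B|/|X|$. The next lemma is a form of the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}.

\begin{lemma}\label{det} For each of the sets $X=\{(\theta_g,b_g):g\in G\}$ and $X=\{(p,\bar p):p\in W\}$,
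$$\sum_\fq\ \sum_{B:\ \mu(B)\ge q^{-2}}\mu(B)^{3/2}\le H^{O(1)}.$$
\end{lemma}

\begin{proof} Let $e=\lceil\exp((\log N)^{1/2})\rceil$ and $n=\binom{e+2}2$. We check below that a non-zero polynomial of degree at most $e$ vanishes at no more than $|X|/(4n)$ points of $X$.

Choose $n$ independent random points of $X$. Let $\Delta$ be the determinant of the monomials of degree at most $e$ at these points. Revealing the rows one at a time, we see that $\Delta\ne0$ with probability at least $3/4$.

Suppose that a class $B$ modulo $\fq$ contains $s_B\ge2$ of the chosen points. By Taylor expansion, every maximal minor of those rows has valuation at least $0+1+1+2+2+2+\cdots\gtrsim s_B^{3/2}$ at $\fq$, where the sum has $s_B$ terms. By Laplace expansion, these contributions add over the classes. The poles of the entries and the archimedean places contribute $O([F:\QQ](neH+n\log n))$ to the product formula. So $\sum_\fq\sum_{s_B\ge2}s_B^{3/2}\le n^{3/2}H^{O(1)}$ whenever $\Delta\ne0$. If $\mu(B)\ge q^{-2}$, then $n\mu(B)$ is large, and with probability at least $1/2$ we have both $\Delta\neq0$ and $s_B\ge n\mu(B)/2$. Taking expectations proves the lemma.

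We now check the claim about polynomials for $G$. A curve of degree $e$ contains at most $e$ of the complex lines $\{\theta p+b=p'\}$ with $p,p'\in W$. It meets each of the others at most $e$ times. Each motion lies on $\gtrapprox r$ of these lines. So the curve contains $\lessapprox N^2e/r=Nke$ motions, which is far fewer than $|G|/(4n)$.

For $W$, it suffices to show that $V=W\cap Z(h)$ has $\lessapprox Ne^{-5}$ points whenever $h$ is an irreducible real polynomial of degree at most $e$. We may assume that $|V|\ge2$. There are $\gtrapprox|V|Nk$ pairs $(p,g)$ with $p\in V$ and $g\in G_p$. Let $D=e^{24}$. Partition $W$ by a polynomial $f$ of degree at most $D$. Cut $Z(h)$ into $O(D)$ arcs and points, each containing $O(N/D)$ points of $V$.

By B\'ezout's theorem, at most $2e$ rotations about a point of $V$ preserve $Z(h)$. So there are $O(N^2eD)$ pairs for which $h\circ g^{-1}$ divides $f$. For any other $g$, at most $eD$ points of $Z(h)$ go to $Z(f)$. The rest of $V_g':=V\cap g^{-1}W$ splits into $O(eD)$ pieces, each lying in one arc or point and going to one open set of the partition. We treat the pieces with at least $\rho=rD^{-5/4}$ points by (\ref{bip}), and the others trivially. The number of pairs is
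$$\lesssim N^2eD+|G|eD\rho+D^3(N^2/D^3)^{3/2}\rho^{-1}\lesssim N^2keD^{-1/4}.$$
So $|V|\lessapprox Ne^{-5}$.
\end{proof}

\subsection{Good primes}

We call $\fq$ \emph{good for $g\in G$} if $\theta_g$ is a unit at $\fq$, $b_g$ is integral at $\fq$, and the class of $(\theta_g,b_g)$ has $\mu\le q^{-2+\eps}$. Otherwise $\fq$ is bad for $g$. At a good prime, $g$ has a reduction $g_\fq$ in the group $\Aff(\FF_q)$ of maps $z\mapsto\theta z+b$ with $\theta\ne0$. By Lemma \ref{det}, the bad primes have weight at most $H^{O(1)}x_1^{-\eps/2}$, on average over $g$.

We call $\fq$ \emph{bad for $p\in W$} in the following three cases, and good otherwise.
\begin{enumerate}
\item[(a)] $p$ is not integral at $\fq$.
\item[(b)] $\fq$ is bad for more than $|G_p|/\log N$ motions of $G_p$.
\item[(c)] More than $N/\log N$ points of $W$ satisfy (a) or (b).
\end{enumerate}
By Proposition \ref{field}(3) and Markov's inequality,
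\begin{equation}\label{badweight}
\text{the bad primes have weight at most $H^{O(1)}x_1^{-\eps/2}$, on average over $p\in W$.}
\end{equation}

Two primes with the same norm might still give the same information. We call an unramified rational prime $q$ \emph{exceptional} if there are distinct $\fq,\fq'$ of norm $q$, and $\alpha,\alpha'\in\Aff(\FF_q)$, so that at least $q^{-1/10}|G|$ motions have both primes good and satisfy $g_{\fq'}=\alpha'g_\fq\alpha$.

\begin{lemma}\label{exc} The exceptional primes satisfy $\sum q^{-2/5}\le H^{O(1)}$.
\end{lemma}

\begin{proof} Choose $g_1,\dots,g_4\in G$ independently at random. Let $z_j\in F$ be the point where $g_1$ and $g_j$ agree. Consider the two numbers
$$\theta_{g_4}/\theta_{g_1}\qquad\text{and}\qquad (z_4-z_2)/(z_3-z_2).$$
When they are defined, they have height $O(H)$. These expressions do not change if we compose all four maps on either side with a fixed affine map.

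Fix an exceptional $q$. With probability at least $q^{-2/5}$, all four motions are among those in the definition. The event that this happens and a denominator vanishes modulo $\fq$ has probability $O(q^{-1+\eps})$, because it confines one motion to $O(q)$ small classes. So with probability at least $q^{-2/5}/2$, each of the two numbers is integral at $\fq$ and $\fq'$ and has the same residue at both.

The primes $\fq,\fq'$ give distinct embeddings $F\to\QQ_q$. They agree on a proper subfield $F'$. If both numbers lie in $F'$, then $g_4$ takes $U=z_2+(z_3-z_2)F'$ onto $g_1U$. By Proposition \ref{field}(4), this has probability at most $S^{-1/10}\le q^{-2/5}/4$. Otherwise, the minimal integer polynomial of one of the numbers has distinct roots in $\mathbb Z_q$ that are congruent modulo $q$. Then $q$ divides its discriminant. These discriminants have $H^{O(1)}$ prime factors, so summing over $q$ proves the lemma.
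\end{proof}

Let $\cQ_i$ be the set of $\fq$ with $q\in(x_i,x_i^A]$, where $q$ is neither ramified nor exceptional. This set is invariant under complex conjugation. Let $\ell_i$ be its weight. By (\ref{mertens}) and Lemma \ref{exc},
$$\ell_i\ge1000.$$
An \emph{admissible} modulus $\fm$ is a product of distinct primes, at most two from each $\cQ_i$. Its norm $m$ is at most $x_{I+1}$. Its residue ring $\mathcal R$ is a product of fields $\FF_q$. We say that $\fm$ is good for a point or a motion if all of its prime factors are.

\subsection{Even distribution}

Fix an admissible $\fm$. For $a\in\mathcal R$ and $X\subset\mathcal R$, let $\nu(a,X)$ be the fraction of $g\in G$ for which $\fm$ is good and $g(a)\in X$. We will prove the following mixing lemma in Section \ref{secmix}.

\begin{lemma}\label{mix} For all $X,X'\subset\mathcal R$,
$$\sum_{a\in X}\nu(a,X')\le|X||X'|/m+x_1^{-\eps}(|X||X'|)^{1/2}.$$
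\end{lemma}

\begin{prop}\label{even} Each residue class modulo an admissible $\fm$ contains $\lessapprox N/m$ points of $W$ for which $\fm$ is good.
\end{prop}

\begin{proof} Let $W^*$ be the set of points for which $\fm$ is good. Let $n_a$ be the number of them with residue $a$, and let $M=\max n_a$. We may assume that $M\ge N/m$. By rules (b) and (c), for each $p\in W^*$, at least half of the motions in $G_p$ have $\fm$ good and take $p$ into $W^*$.

Let $G_{aa'}$ be the set of motions counted by $\nu(a,\{a'\})$. We count the pairs $(g,p)$, where $g\in G_{aa'}$, the point $p\in W^*$ has residue $a$, and $gp\in W^*$. Optimizing $\rho$ in (\ref{bip}), we see that there are $\lesssim(n_an_{a'})^{3/4}|G_{aa'}|^{1/2}+|G_{aa'}|$ of them. Summing over $a'$ gives
$$n_aNk\lessapprox n_a^{3/4}|G|^{1/2}\sum_{a'}n_{a'}^{3/4}\nu(a,\{a'\})^{1/2}+|G|.$$
If $n_a\ge M/\log N$, then the last term is negligible, because $r$ is much larger than $m$.

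Let $X_t=\{a:n_a\ge tM\}$. We split the sum according to whether $a'\in X_t$, and we apply Cauchy--Schwarz to both parts. For some $\kappa=\delta^C$ and all $a$ with $n_a\ge M/\log N$, we get
\begin{equation}\label{split}
\kappa\Big(\frac{n_a}M\Big)^{1/4}\le t^{1/4}+\Big(\frac{1}{2N}\sum_{a'\in X_t}n_{a'}\Big)^{1/2}\nu(a,X_t)^{1/2}.
\end{equation}
Both factors in the last term are at most $1$.

Put $X=X_{\kappa^5}$ and $X'=X_{\kappa^{10}}$. Both sets have size $\lessapprox N/M$. Taking $n_a=M$ and $t=\kappa^5$ in (\ref{split}) shows that $|X|\gtrapprox N/M$. Taking $a\in X$ and $t=\kappa^{10}$ shows that $\nu(a,X')\gtrapprox1$. Now Lemma \ref{mix} gives
$$N/M\lessapprox(N/M)^2/m+x_1^{-\eps}N/M.$$
The last term is negligible, so $M\lessapprox N/m$.
\end{proof}

\section{Distinct distances}

We now finish the proof of Theorem \ref{alg}. Let $V$ be the set of points of $P_1$ whose bad primes have weight at most $1/10$. By (\ref{badweight}), $|V|\gtrapprox N$.

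We consider isometries of both orientations, written as $g(z)=\theta z+b$ or as $g(z)=\overline{\theta z+b}$. Theorem \ref{gk} holds for both kinds, as we see by applying it to $V\cup\bar V$. If $|V_g|\ge2$, then $\theta$ lies in $F$ and has height $O(H)$. Put $\fq^g=\fq$ in the first case and $\fq^g=\bar\fq$ in the second.

We call $\fq$ \emph{usable} for $g$ and $p\in V_g$ if $\theta$ is a unit at $\fq$, $\fq$ is good for $p$, and $\fq^g$ is good for $gp$. We say that $\fq$ \emph{belongs to} the triple $(g,p_1,p_2)$, where $p_1,p_2\in V_g$, if it is usable for both points and $p_1\equiv p_2\pmod\fq$. In that case we also have $gp_1\equiv gp_2\pmod{\fq^g}$.

Let $\omega_i$ be the number of primes of $\cQ_i$ that belong to the triple. We call the triple \emph{irregular} if $|\omega_i-\ell_i|\ge\ell_i/4$ for at least $I/3$ values of $i$, and regular otherwise. Let $r_0=\exp((\log N)^{1/2})$.

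\begin{lemma}\label{irreg} There is an absolute constant $c_1\in(0,1/2)$ so that the following holds. The number of irregular triples with $|V_g|\ge r_0$ is $\lessapprox N^3(\log N)^{1-c_1}$. The number of irregular triples with $g=\mathrm{id}$ is $\lessapprox N^2(\log N)^{-c_1}$.
\end{lemma}

\begin{proof} Let $\mathcal N=N^3\log N$ in the first case and $\mathcal N=N^2$ in the second. We allow $p_1=p_2$. For admissible $\fm$, we claim that there are $\lessapprox\mathcal N/m$ triples to which all the primes of $\fm$ belong.

In the second case, this is immediate from Proposition \ref{even}. In the first case, there are $m^2$ choices for the residue classes of $p_1$ and $gp_1$, modulo $\fm$ or $\bar\fm$. Each choice gives $\lessapprox(N/m)^3\log N$ distance quadruples, by Proposition \ref{even} and Theorem \ref{gk}. The triples with $p_1=p_2$ number $\lesssim N^3/r_0\le N^3/m$. This proves the claim.

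Since $(\omega+1)^2=\omega(\omega-1)+3\omega+1$, the claim gives
\begin{equation}\label{moment}
\sum_{\text{triples}}\ \prod_{i\le I}\Big(\frac{\omega_i+1}{\ell_i}\Big)^2\lessapprox\mathcal N\prod_{i\le I}\frac{\ell_i^2+3\ell_i+1}{\ell_i^2}\le\mathcal N\,(1.004)^I.
\end{equation}
We use positivity to turn this upper bound into a two-sided estimate. For fixed $g$, define
$$u_i(p_1,p_2)=\sum_{\fq\in\cQ_i\text{ usable for }p_1,p_2}\big(1_{p_1\equiv p_2\ (\fq)}-1/q\big).$$
The omitted primes have weight at most $1$. So $\omega_i-\ell_i\le u_i\le\omega_i-\ell_i+1$.

The kernel $1_{a=a'}-1/q$ on $\FF_q$ is positive semidefinite. So each $u_i$ is a positive semidefinite kernel on $V_g$. By the Schur product theorem, so is every monomial in the $u_i$, and hence its sum over $V_g\times V_g$ is non-negative. Therefore
$$\sum_{\text{triples}}\prod_i\big(1+u_i^2/\ell_i^2\big)\le\sum_{\text{triples}}\prod_i\big(1+u_i/\ell_i\big)^2\lessapprox\mathcal N\,(1.004)^I,$$
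where the last step is (\ref{moment}). An irregular triple has $|u_i|\ge\ell_i/5$ for $I/3$ values of $i$. So it contributes at least $(1.04)^{I/3}\ge(1.013)^I$ to the left side. Since $I\gtrsim\log\log N$, the lemma follows.
\end{proof}

We call a pair $(p_1,p_2)\in V^2$ \emph{doubly congruent} if, for some $\fq$ in some $\cQ_i$, the primes $\fq$ and $\bar\fq$ are good for both points and $p_1\equiv p_2$ modulo both primes. Such a pair lies in one class $B$ of $\{(p,\bar p):p\in W\}$ modulo $\fq$. By Proposition \ref{even}, this class accounts for $\lessapprox|B|^{3/2}(N/q)^{1/2}$ pairs. For each $\fq$, the classes with $\mu(B)<q^{-2}$ contain $O(N^2q^{-2})$ pairs in total. So by Lemma \ref{det}, at most $N^2H^{O(1)}x_1^{-1/2}$ pairs are doubly congruent.

Let $\mathcal E$ be the set of pairs of distinct points of $V$ that are not doubly congruent and for which $(\mathrm{id},p_1,p_2)$ is regular. If $c$ is small, then $|\mathcal E|\ge|V|^2/2$. By Cauchy--Schwarz, the number of distance quadruples in $\mathcal E\times\mathcal E$ is at least
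\begin{equation}\label{lower}
|\mathcal E|^2/|d(P)|\gtrapprox N^3\log N.
\end{equation}

Consider such a quadruple $(p_1,p_2,p_3,p_4)$. Let $g^+$ and $g^-$ be the orientation-preserving and orientation-reversing isometries taking $(p_1,p_2)$ to $(p_3,p_4)$. We claim that one of the triples $(g^\pm,p_1,p_2)$ is irregular.

Suppose not. Then for some $i$, all three of the triples with $g^+$, $g^-$ and $\mathrm{id}$ have $|\omega_i-\ell_i|<\ell_i/4$. A prime that belongs to either of the first two triples belongs to the third. Since $\frac34+\frac34>\frac54$, some $\fq$ belongs to both of the first two. Using $g^+$, we get $p_3\equiv p_4$ modulo $\fq$. Using $g^-$, we get $p_3\equiv p_4$ modulo $\bar\fq$. Both primes are good for $p_3$ and $p_4$. So $(p_3,p_4)$ is doubly congruent, which is a contradiction.

By Theorem \ref{gk}, there are $O(N^3\log r_0)$ quadruples with $|V_{g^+}|<r_0$ or $|V_{g^-}|<r_0$. Lemma \ref{irreg} bounds the others. Comparing with (\ref{lower}), we get
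$$N^3\log N\le\delta^{-C}N^3(\log N)^{1-c_1}.$$
This is false if $c<c_1/C$. Theorem \ref{alg} is proved, apart from Lemma \ref{mix}.

\subsection{The proof of the mixing lemma}\label{secmix}

We follow the method of Bourgain and Gamburd \cite{BG}, with a sum-product step as in \cite{BKT}. We need the non-commutative Balog--Szemer\'edi--Gowers theorem, in the following form.

\begin{theorem}\label{bsg} (Theorem 5.4 in \cite{Ta}) Let $X$ be a finite subset of a group, and let $K\ge2$. Suppose that $\gamma_1\gamma_2^{-1}=\gamma_3\gamma_4^{-1}$ has at least $|X|^3/K$ solutions in $X$. Then there is a symmetric set $\cH$ containing the identity, with $|\cH^n|\le K^{O(n)}|X|$ for all $n\ge1$, so that some translate $\gamma_0\cH$ contains $K^{-O(1)}|X|$ elements of $X$.
\end{theorem}

Let $V_\fq$ be the space of functions on $\FF_q$ with mean zero. It is an irreducible representation of $\Aff(\FF_q)$ of dimension $q-1$. We have $\ell^2(\mathcal R)=\bigotimes_{\fq|\fm}(\CC\oplus V_\fq)$. Consider the operator with matrix $\nu(a,\{a'\})$. It preserves each summand in the expansion of this product. The constants give the first term in Lemma \ref{mix}. So it suffices to show that the operator has norm at most $x_1^{-\eps}$ on every other summand.

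Fix a summand, and let $i$ be the largest index for which it involves a prime of $\cQ_i$. Its primes from earlier ranges have norms with product at most $x_i^{\eps/2}$. We sort the motions by their reductions at those primes. This splits the operator into at most $x_i^\eps$ terms. Each term is a unitary operator tensored with an operator of the form
$$\pi(\sigma)=\sum_\gamma\sigma(\gamma)\pi(\gamma).$$
Here $\pi$ is $V_\fq$ or $V_{\fq_1}\otimes V_{\fq_2}$, with primes from $\cQ_i$. The measure $\sigma$ has mass at most $1$, and it comes from motions for which these primes are good. So its image in each $\Aff(\FF_{q_j})$ is pointwise at most $q_j^{-2+\eps}$. Let $q$ be the larger norm. We will prove that $\|\pi(\sigma)\|\le q^{-2\eps}$.

For one prime, Plancherel's formula gives $\|\pi(\sigma)\|^2\le q\|\sigma\|_2^2\le q^{-1+\eps}$. So suppose that there are two primes, with $q_1\le q_2=q$, and that $\|\pi(\sigma)\|>q^{-2\eps}$. For any function $\phi$ on $\Aff(\FF_{q_1})\times\Aff(\FF_{q_2})$, Plancherel's formula gives
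\begin{equation}\label{planch}
\|\pi(\phi)\|^2\le q_1q_2\|\phi\|_2^2.
\end{equation}
Taking $\phi=\sigma$ shows that $q_1\ge q^{1-5\eps}$.

Let $X$ be the set where $\sigma\ge q^{-2-6\eps}$, so that $|X|\le q^{2+6\eps}$. By (\ref{planch}), the rest of $\sigma$ contributes at most $q^{-3\eps}$ to the norm. Now apply (\ref{planch}) to the convolution of $\sigma1_X$ with its reflection. It shows that $\gamma_1\gamma_2^{-1}=\gamma_3\gamma_4^{-1}$ has $q^{6-O(\eps)}$ solutions in $X$. In particular $|X|\ge q^{2-O(\eps)}$. Theorem \ref{bsg} gives $\cH$ and $\gamma_0$ with
$$|\cH^n|\le q^{2+O(n\eps)},\qquad \sigma(\gamma_0\cH)\ge q^{-O(\eps)}.$$
So each of the two projections of $\cH$ has at least $q^{2-O(\eps)}$ elements. We take $\eps$ small enough for the steps below.

First, both projections are injective on $\cH^{50}$. Otherwise $\cH^{100}$ contains a non-trivial element of the kernel of one projection. A non-trivial element of $\Aff(\FF_{q_j})$ has a centralizer of size at most $q_j$. So our element has $q^{1-O(\eps)}$ conjugates by $\cH$, all in the same kernel. Multiplying by $\cH$ gives $|\cH^{103}|\ge q^{3-O(\eps)}$, a contradiction.

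Next, let $\mathcal T\subset\FF_{q_1}\times\FF_{q_2}$ be the set of translations in $\cH^{24}$. The first projection of $\cH$ is too large to be commutative. So some commutator in $\cH^4$ is a translation $(t_1,t_2)$ with $t_1\ne0$. The set $\Theta$ of first multipliers $\theta_1$ of elements of $\cH$ has more than $q_1^{3/4}$ elements. The standard bound $q_1^{1/2}|\Theta|$ for bilinear character sums then gives $\Theta\Theta+\Theta\Theta+\Theta\Theta=\FF_{q_1}$. Conjugating $(t_1,t_2)$ by $\cH^2$ and adding three conjugates, we see that $\mathcal T$ projects onto $\FF_{q_1}$.

By the injectivity on $\cH^{50}$, the set $\mathcal T$ is the graph of an injective additive map $\FF_{q_1}\to\FF_{q_2}$, and it is invariant under conjugation by $\cH$. Therefore $q_1=q_2$, the map is multiplication by some $\lambda\ne0$, and every element of $\cH$ has the form $(\theta z+b_1,\theta z+b_2)$.

The map taking such a pair to $\theta z+b_2-\lambda b_1$ is a homomorphism. It kills $\mathcal T$, and hence all commutators of elements of $\cH$. So the image of $\cH$ is commutative. It contains an element with $\theta\ne1$, so it has a common fixed point $z_0$. Put $\alpha(z)=\lambda z+z_0$. Then $\gamma_2=\alpha\gamma_1\alpha^{-1}$ for every $(\gamma_1,\gamma_2)\in\cH$. Since $\sigma(\gamma_0\cH)\ge q^{-1/10}$, the prime $q$ is exceptional. This contradicts the definition of $\cQ_i$.

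This proves Lemma \ref{mix}, and with it Theorems \ref{alg} and \ref{main}.

\end{document}
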